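# The Lane–Emden equation in a half-space: positive solutions for $n\ge12$, and none for $n=3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been an open problem whether $-\Delta u=u^p$, $p>1$, can have a positive classical solution in a half-space with zero boundary values. We show that it can: for instance, $-\Delta u=u^2$ has such a solution in $\mathbb R^n_+$ for every $n\ge12$. The solution concentrates along two sheets whose width is governed by a Choquard equation. We also prove that in $\mathbb R^3_+$ there is no positive solution for any $p>1$.

## 1. Introduction

Let $p>1$ and $\mathbb R^n_+=\{x_n>0\}$. We consider solutions $u\in C^2(\mathbb R^n_+)\cap C(\overline{\mathbb R^n_+})$ of
$$-\Delta u=u^p,\quad u>0\quad\text{in }\mathbb R^n_+,\qquad u=0\quad\text{on }\partial\mathbb R^n_+. \tag{P}$$

**Previous results.** Gidas and Spruck [13] proved in 1981 that (P) has no solution if $p\le\frac{n+2}{n-2}$. For larger $p$, the known nonexistence theorems need an extra hypothesis.

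- There is no *bounded* solution. This is due to Dancer [5] and Farina [12] for restricted $p$, and to Chen, Lin and Zou [3] for all $p$.
- There is no solution that is *monotone in $x_n$*, and hence none that is *bounded on finite strips* (Dupaigne, Sirakov and Souplet [10]).
- There is no solution that is *stable outside a compact set* (Dupaigne, Farina and Petitt [9]).

In November 2026 the last two results were extended to the Lane–Emden system by Li and Souplet [15] and by Cheng, Huang and Zou [4]. The unrestricted problem remained open. As noted in [15], it was unknown, except for $n=2$, whether every solution is monotone. We show that the answer depends on the dimension.

**Theorem 1.** *Let $N\ge6$ and $k$ be integers with $(N-3)(k-3)>6$. Let $n=N+k$ and $p=\frac{N+2}{N-2}$. Then (P) has a solution. It tends to $0$ uniformly as $x_n\to\infty$. Writing $x=(y,z)\in\mathbb R^k\times\mathbb R^N_+$, it satisfies*
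$$\max_z u(y,z)\approx|y|^{\frac{N-2}{N-3}}\qquad\text{as }|y|\to\infty.$$
*In particular, (P) with $p=2$ has a solution for every $n\ge12$.*

Thus the extra hypotheses in [3, 9, 10] cannot be removed. Taking equal components, neither can those in [4, 15]. For $n\ge14$ the theorem covers every $N$ with $6\le N\le n-4$.

**Theorem 2.** *If $n=3$, then (P) has no solution for any $p>1$.*

Theorem 2 is new for $p>5$. We do not decide the supercritical problem for $4\le n\le11$, or for the remaining exponents when $n\ge12$.

**Method.** We use auxiliary tools from the approach of Moroz and Van Schaftingen [16] to Choquard equations. They combine the Agmon–Allegretto–Piepenbrink positivity principle with Green-function and Phragmén–Lindelöf bounds for Hardy-type operators. The comparison either gives a contradiction or identifies a decay rate, which is then realised by explicit supersolutions. A similar comparison gives the first estimates in the proof of Theorem 2. For Theorem 1, explicit supersolutions control the linearised problem and prove that the solution is positive.

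For Theorem 1 we place two bubbles of width $\mu(y)$ in each slice $\{y\}\times\mathbb R^N_+$, at a position where their mutual interaction cancels their interaction with the boundary. The force on them does not cancel, and it displaces them by a Newtonian potential of $\mu^{N-2}$. To leading order, $\mu$ then solves one of the equations studied in [16]:
$$-\Delta\mu=c\,\big(|y|^{2-k}*\mu^{N-2}\big)\,\mu^{N-3}\quad\text{in }\mathbb R^k .$$
A decaying solution of this equation produces a solution of (P) that is unbounded on a strip.

The reduction scheme is modelled on work on bubbling along compact submanifolds [6, 7, 8], and the interaction function is that of [1]. Theorem 2 also uses the Pohozaev identity on well-chosen spheres, as in [19, 20], and the translation identity of [11].

## 2. The positivity principle

**Lemma 2.1.** *Let $O\subset\mathbb R^n$ be open and $Q\in L^\infty_{\rm loc}(O)$. Let $\Theta\in C^2(O)\cap C(\overline O)$ be positive on $\overline O$, with $-\Delta\Theta\ge Q\Theta$ in $O$.*

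*(a) $\int Q\varphi^2\le\int|\nabla\varphi|^2$ for all $\varphi\in C_c^\infty(O)$.*

*(b) Suppose $v\in C^1(O)\cap C(\overline O)$ satisfies $-\Delta v\le Qv$ weakly, $v\le0$ on $\partial O$, and $v=o(\Theta)$ at infinity. Then $v\le0$.*

*Proof.* For (a), test with $\varphi^2/\Theta$. For (b), let $t>0$. The set $\{v>t\Theta\}$ is relatively compact in $O$, and $\operatorname{div}(\Theta^2\nabla(v/\Theta))\ge0$ on it. By the weak maximum principle it is empty. ∎

## 3. Set-up for Theorem 1

### Scales

Put
$$m=\tfrac{N-2}2\ge2,\qquad\theta=\tfrac2{N-3},\qquad\tau=m+\tfrac12,\qquad\sigma=\tfrac18,\qquad f(u)=|u|^{p-1}u .$$
Then $p=1+2/m\le2$ and $2<\tau<N-2$. Since $(N-3)(k-3)\ge7$,
$$1<\theta(\tau+1)<k-2,\qquad 2\theta<k-2,\qquad\theta(m+1+\sigma)<\tfrac{k-1}2. \tag{3.1}$$
For a large parameter $T$ define
$$L(y)=(T^2+|y|^2)^{1/2},\qquad\ell=L^{-\theta},\qquad\varepsilon=T^{-\theta}.$$
Thus $\ell\le\varepsilon$ and $L^{-1}=\ell^{m-1/2}$. Constants in $\lesssim$, $\approx$ and $O(\cdot)$ are independent of $T$, which is always taken large. We write $\langle\cdot,\cdot\rangle$ for the $L^2(\mathbb R^N_z)$ product at fixed $y$.

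### Bubbles

For $\lambda=(\lambda_0,\dots,\lambda_N)=(\mu,\xi)\in(0,\infty)\times\mathbb R^N$ let
$$U(z)=\Lambda\mu^m(\mu^2+|z-\xi|^2)^{-m},\qquad \Lambda=(N(N-2))^{m/2},\qquad Z_j=\partial_{\lambda_j}U\quad(0\le j\le N).$$
Then $-\Delta_zU=U^p$. A superscript $\circ$ denotes the case $\lambda=(1,0)$.

We use the classical nondegeneracy theorem [2, 18]. The operator $-\Delta-p(U^\circ)^{p-1}$ has exactly one negative eigenvalue $-\omega^2$. This eigenvalue is simple, and its $L^2$-normalised eigenfunction $Y^\circ$ is radial and decays exponentially with all its derivatives. The kernel of the operator in $\dot H^1(\mathbb R^N)$ is spanned by $Z_0^\circ,\dots,Z_N^\circ$.

Set $Z_{-1}=Y=\mu^{-N/2}Y^\circ((z-\xi)/\mu)$ and $\Omega=\omega/\mu$. For $-1\le j\le N$ we have $Z_j=\mu^{-N/2}Z_j^\circ((z-\xi)/\mu)$, and
$$\langle Z_i,Z_j\rangle=A_j\delta_{ij},\qquad A_{-1}=1,\quad A_1=\dots=A_N,$$
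with $A_j>0$ independent of $\lambda$. Choose $K_j^\circ\in C_c^\infty(\mathbb R^N)$ with $\langle K_i^\circ,Z_j^\circ\rangle=\delta_{ij}$, and put $K_j=\mu^{-N/2}K_j^\circ((z-\xi)/\mu)$.

### The configuration

Let $\Gamma$ be the group of order four generated by $z_1\mapsto-z_1$ and $z_N\mapsto-z_N$. Let $\chi(\gamma)=-1$ if $\gamma$ changes the sign of $z_N$, and $\chi(\gamma)=1$ otherwise.

We work on all of $\mathbb R^n$. A function $v$ is *symmetric* if it is radial in $y$ and $v(y,\gamma z)=\chi(\gamma)v(y,z)$ for all $\gamma\in\Gamma$. Such a function vanishes on $\{z_N=0\}$. Write $Sv(y,z)=\sum_\gamma\chi(\gamma)v(y,\gamma z)$.

For $\xi_1,\xi_N>0$ let
$$\Psi(\xi)=\sum_{\gamma\ne1}\chi(\gamma)|\xi-\gamma\xi|^{-2m}=4^{-m}\big(\xi_1^{-2m}-\xi_N^{-2m}-(\xi_1^2+\xi_N^2)^{-m}\big).$$
As a function of $\xi_N$, it has positive derivative and increases from $-\infty$ to a positive limit. By homogeneity we can fix $\xi^*$ with
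$$\xi^*_1,\ \xi^*_N\ge5,\qquad\Psi(\xi^*)=0,\qquad\nu:=\nabla\Psi(\xi^*)\ne0 .$$
Let $B=B_2(\xi^*)\subset\mathbb R^N$, and fix $\eta\in C_c^\infty(B)$ with $\eta=1$ on $B_1(\xi^*)$. Put
$$d(y,z)=\ell(y)+\operatorname{dist}(z,\Gamma\xi^*).$$

A radial function $\lambda=(\mu,\xi)\in W^{2,\infty}(\mathbb R^k)$ is *admissible* if
$$\mu\ge\ell/C_0,\qquad\mu+|\xi-\xi^*|+L|\nabla\lambda|+L^2|\nabla^2\lambda|\le C_0\ell .$$
The constant $C_0$ is fixed in Lemma 5.1, and all estimates are uniform over admissible $\lambda$. From now on $U,Z_j,K_j$ are evaluated at $\lambda(y)$. Define
$$V=SU,\qquad H=V-U,\qquad P=p|V|^{p-1}.$$

For $i=0,1,2$, the chain rule gives on $\mathbb R^n$
$$U\approx\ell^m(\ell+|z-\xi^*|)^{-2m},\qquad|\nabla_y^iU|+\ell|\nabla^i_yZ_j|\lesssim L^{-i}U,\qquad P\lesssim\ell^2d^{-4}. \tag{3.2}$$
On $\mathbb R^k\times B$ we also have
$$|H|\le U/2,\qquad|H|\lesssim\ell^m,\qquad|\nabla_y^iY|\lesssim L^{-i}\ell^{-m-1}e^{-cd/\ell}. \tag{3.3}$$

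Let $\rho_j=(\Delta_z+P)(\eta Z_j)-\delta_{j,-1}\Omega^2\eta Y$. It is the sum of $(P-pU^{p-1})\eta Z_j$ and terms containing derivatives of $\eta$. Since $p\le2$,
$$\big||s+t|^{p-1}-s^{p-1}\big|\le s^{p-2}|t|\qquad(s>0,\ t\in\mathbb R). \tag{3.4}$$
Hence
$$|\rho_j|\lesssim\ell^{m-1}d^{-2},\qquad|\rho_{-1}|\lesssim\ell^{m-3}e^{-cd/\ell}. \tag{3.5}$$
We will often use that $\int_Bd^{-s}dz$ is $O(\ell^{N-s})$ for $s>N$, $O(|\log\ell|)$ for $s=N$, and $O(1)$ for $s<N$.

## 4. The linear problem

Define the following weight and norms, none of which depends on $\lambda$:
$$W=\ell\,(\ell/d)^\tau,\qquad\|\phi\|=\sup\frac{|\phi|+\ell|\nabla\phi|}W,\qquad\|h\|_*=\operatorname{ess\,sup}\frac{|h|}{W(d^{-2}+L^{-2})}.$$

### Positive supersolutions

Let $\beta=\theta(\tau+1)$ and
$$\Theta_i=L^{-\beta+i}\sum_{\gamma\in\Gamma}|z-\gamma\xi^*|^{-\tau+i},\qquad i=0,1 .$$
For $s>0$ we have $-\Delta_yL^{-s}\ge s(k-2-s)L^{-s-2}$ and $-\Delta_z|z|^{-s}=s(N-2-s)|z|^{-s-2}$. By (3.1) and (3.2), there are $\delta_0>0$ and $M\ge2$, independent of $T$, such that on $\mathcal O=\{d>M\ell\}$
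$$-\Delta\Theta_i\ge2\delta_0(d^{-2}+L^{-2})\Theta_i,\qquad P\le\delta_0d^{-2},\qquad\Theta_0\approx W,\qquad\Theta_1\approx Ld\,W. \tag{4.1}$$
Since $Ld\ge\max(L^{1-\theta},d)$ and $\theta<1$, we have $W=o(\Theta_1)$ at infinity.

### The limit problem

**Lemma 4.1.** *Let $\Phi(t,\zeta)$ solve $\Delta\Phi+pU^\circ(\zeta)^{p-1}\Phi=0$ in $\mathbb R^k\times\mathbb R^N$. Suppose $|\Phi|\le C(1+|\zeta|)^{-\tau}$, and $\langle\Phi(t,\cdot),Z_j^\circ\rangle=0$ for all $t$ and $-1\le j\le N$. Then $\Phi=0$.*

*Proof.* Interior estimates on balls of radius $(1+|\zeta|)/2$ give $|D^i\Phi|\le C_i(1+|\zeta|)^{-\tau-i}$. Let $v$ be a first derivative of $\Phi$ in $t$. It satisfies the same equation and orthogonality conditions. Since $2(\tau+1)>N$, the function $I(t)=\int v^2d\zeta$ is smooth and bounded.

Translate in $t$ along a maximising sequence for $I$ and pass to a limit. This preserves the hypotheses and the value of $\sup I$, so we may assume that $I$ attains its supremum at $0$. Then
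$$0\ge\tfrac12\Delta I(0)\ge\int\big(|\nabla_\zeta v|^2-p(U^\circ)^{p-1}v^2\big)(0,\zeta)\,d\zeta .$$
By nondegeneracy and orthogonality, $v(0,\cdot)=0$. So $I\equiv0$, and $\Phi$ is independent of $t$. It therefore lies in the kernel in $\dot H^1$, and orthogonality gives $\Phi=0$. ∎

### Solvability

Given $h$, we look for $\phi$ and radial $c_j\in L^\infty_{\rm loc}(\mathbb R^k)$ with
$$(\Delta+P)\phi=h+\sum_{j=-1}^Nc_j(y)\,SK_j,\qquad\langle\phi,\eta Z_j\rangle=0\quad\text{for all }y,\,j. \tag{4.2}$$

**Proposition 4.2.** *Let $T$ be large and $\lambda$ admissible. Let $h$ be symmetric with $\|h\|_*<\infty$. Then (4.2) has a unique symmetric solution with $\|\phi\|<\infty$. It satisfies*
$$\|\phi\|\lesssim\|h\|_*,\qquad|c_j+\langle h,\eta Z_j\rangle|\lesssim\ell^{2m+1/2}\|\phi\|. \tag{4.3}$$

*Proof.* We also consider (4.2) on $\mathcal C_R=\{|y|<R\}\times\mathbb R^N$, for $1\le R\le\infty$, with $\phi=0$ on $\partial\mathcal C_R$.

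*Step 1: the multipliers.* The differential equation alone implies
$$\Delta_y\langle\phi,\eta Z_j\rangle=c_j+\langle h,\eta Z_j\rangle+\mathcal R_j-\delta_{j,-1}\Omega^2\langle\phi,\eta Y\rangle, \tag{4.4}$$
where
$$\mathcal R_j=2\langle\nabla_y\phi,\eta\nabla_yZ_j\rangle+\langle\phi,\eta\Delta_yZ_j-\rho_j\rangle .$$
Since $2<\tau<N-2$, we have $\int_BWU\,dz\lesssim\ell^{m+3}$ and $\int_BWd^{-2}dz\lesssim\ell^{m+3/2}$. By (3.2) and (3.5),
$$|\mathcal R_j|\lesssim(\ell^{m+1}L^{-1}+\ell^{2m+1/2})\|\phi\|\lesssim\ell^{2m+1/2}\|\phi\|,\qquad|\langle h,\eta Z_j\rangle|\lesssim\ell^m\|h\|_* .$$
For a solution of (4.2), this gives the second estimate in (4.3). Also, $K_j$ is $O(\ell^{-m-1})$ and is supported where $d\lesssim\ell$. So $\tilde h=h+\sum c_jSK_j$ satisfies
$$\|\tilde h\|_*\lesssim\|h\|_*+\varepsilon\|\phi\|. \tag{4.5}$$

*Step 2: the outer estimate.* Let $b=\|\tilde h\|_*+\sup_{d\le M\ell}|\phi|/W$. By (4.1), Lemma 2.1(b) applies in $\mathcal O\cap\mathcal C_R$ with $Q=P$, $\Theta=\Theta_1$ and $v=\pm\phi-Cb\,\Theta_0$, for a large constant $C$. It gives $|\phi|\lesssim bW$. Interior and boundary gradient estimates on balls of radius $\ell$ then give
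$$\|\phi\|\lesssim\|\tilde h\|_*+\sup_{d\le M\ell}|\phi|/W . \tag{4.6}$$

*Step 3: the a priori bound, uniformly in $R$.* Suppose it fails. Then there are $T_i\to\infty$, radii $R_i$, admissible parameters, and solutions with $\|\phi_i\|=1$ and $\|h_i\|_*\to0$. By (4.5), $\|\tilde h_i\|_*\to0$. By (4.6) and symmetry, $|\phi_i|\ge cW$ at some point $(y_i,z_i)$ with $|z_i-\xi^*|\le M\ell(y_i)$.

Let $(\mu^i,\xi^i)$ be the value of the $i$-th parameter at $y_i$, and set
$$\Phi_i(t,\zeta)=\phi_i(y_i+\mu^it,\ \xi^i+\mu^i\zeta)/\mu^i .$$
Since $|\nabla\lambda|\lesssim\varepsilon/T$, the rescaled parameters converge locally uniformly to $(1,0)$. A subsequence of $\Phi_i$ converges locally uniformly to some $\Phi\not\equiv0$ with $|\Phi|\lesssim(1+|\zeta|)^{-\tau}$.

The limit solves the equation of Lemma 4.1 in $D\times\mathbb R^N$. Here either $D=\mathbb R^k$, or $D$ is a half-space and $\Phi$ vanishes on the boundary. In the second case we extend $\Phi$ by odd reflection. The orthogonality conditions pass to the limit by dominated convergence, because $\tau+2m>N$. This contradicts Lemma 4.1. The a priori bound follows, and so does uniqueness.

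*Step 4: existence.* Fix $T$ and $R<\infty$. Define $c_j$, as an affine function of $\phi$, by requiring the right side of (4.4) to vanish. The differential equation becomes $\Delta\phi+\mathcal K\phi=h'$, where $h'=h-\sum\langle h,\eta Z_j\rangle SK_j$ and $\mathcal K$ is linear with
$$|\mathcal K\phi|\le C_{R,T}(1+|z|)^{-\tau-4}\|\phi\| .$$
For any solution with zero boundary values, $\langle\phi,\eta Z_j\rangle$ is harmonic in $y$ and vanishes on $|y|=R$. So the orthogonality conditions hold automatically.

For each $s>0$, the inverse Dirichlet Laplacian on $\mathcal C_R$ maps functions that are $O((1+|z|)^{-s})$ to functions whose local $C^{1,1/2}$ norms have the same decay. To see this, use the barrier $(2R^2-|y|^2)(A^2+|z|^2)^{-s/2}$ with $A$ large. Hence $\Delta^{-1}\mathcal K$ is compact on the space of symmetric $C^1$ functions with finite norm and zero boundary values.

Step 3 and the Fredholm alternative give a solution on $\mathcal C_R$. Letting $R\to\infty$, with Step 3 and local elliptic estimates, gives a solution on $\mathbb R^n$. ∎

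## 5. The equations for the parameters

Let $\mathcal G$ be the set of radial measurable functions $g=(g_{-1},g_0,\dots,g_N)$ on $\mathbb R^k$ with
$$|g_{-1}|\le\ell^{2m+\sigma},\qquad|g_j|\le\ell^{2m+\sigma/2}\quad(j\ge0).$$
In the weak-$*$ topology of $L^\infty$, this set is convex, compact and metrisable. Put $q=2m=N-2$ and $\kappa=\frac\Lambda2\int(U^\circ)^p$.

### The Choquard system

**Lemma 5.1.** *There is $C_0$ such that, for $T$ large and $g\in\mathcal G$, the system*
$$A_0\Delta\mu+q\kappa\,\mu^{q-1}\,\nu\cdot(\xi-\xi^*)=g_0,\qquad A_1\Delta\xi+\kappa\mu^q\nu=(g_1,\dots,g_N) \tag{5.1}$$
*has an admissible solution $\lambda[g]$. The map $g\mapsto\lambda[g]$ is continuous from $\mathcal G$ to $C^1_{\rm loc}$.*

*Proof.* Let $X_s$ be the space of radial functions on $\mathbb R^k$ with finite norm $\operatorname{ess\,sup}(1+|t|)^s|v(t)|$. Note that $\theta q=\theta+2$. Choose $b_1,b_2>0$ with $A_0=q\kappa b_1^{q-2}b_2$ and $A_1b_2=\kappa|\nu|^2b_1^q$. Substitute
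$$\mu=\varepsilon b_1v_1(y/T),\qquad\nu\cdot(\xi-\xi^*)=\varepsilon b_2v_2(y/T).$$
The first equation and the $\nu$-component of the second become
$$\Delta v_1+v_1^{q-1}v_2=\tilde g_1,\qquad\Delta v_2+v_1^q=\tilde g_2,\qquad\|\tilde g_i\|_{X_{\theta+2}}\lesssim\varepsilon^{\sigma/2}. \tag{5.2}$$

The inequality $2\theta<k-2$ says that $q>\frac{k+2}{k-2}$. By [17, Theorem 9.1], the radial solution of $-\Delta w=w^q$ with $w(0)=1$ is positive on $\mathbb R^k$, and $|t|^2w^{q-1}\to\theta(k-2-\theta)$ at infinity. In particular $w\approx(1+|t|)^{-\theta}$. The pair $(w,w)$ solves (5.2) with $\tilde g=0$.

Write $v_i=w+h_i$. In the unknowns $h_1-h_2$ and $qh_1+h_2$, the linearisation of (5.2) is diagonal, with entries
$$\Delta-w^{q-1}\qquad\text{and}\qquad\Delta+qw^{q-1}.$$
The first operator, like $\Delta$ itself, has a bounded inverse $X_{\theta+2}\to X_\theta$. This follows from the positive supersolution $(1+|t|^2)^{-\theta/2}$.

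For the second operator, take the regular radial solution of $\Delta h+qw^{q-1}h=\tilde g$ with $h(0)=0$. Writing $h=|t|^{-\theta}X(\log|t|)$, we get
$$X''+(k-2-2\theta)X'+\big(q|t|^2w^{q-1}-\theta(k-2-\theta)\big)X=|t|^{\theta+2}\tilde g .$$
The coefficients of $X'$ and $X$ have positive limits at infinity. So the homogeneous equation is uniformly exponentially stable for large $|t|$, and $\|h\|_{X_\theta}\lesssim\|\tilde g\|_{X_{\theta+2}}$.

The remaining terms in (5.2) are homogeneous polynomials of degree $q$ in $(w,h_1,h_2)$, at least quadratic in $(h_1,h_2)$. They map $X_\theta^2$ to $X_{\theta+2}$. By the contraction principle, a fixed small ball of $X_\theta^2$ contains exactly one solution with $(qh_1+h_2)(0)=0$, and its norm is $O(\varepsilon^{\sigma/2})$. Thus $\mu\approx\ell$.

Define $\xi-\xi^*=O(\ell)$ as the decaying solution of the second equation in (5.1). By uniqueness of decaying solutions, this is consistent with $v_2$. Now $|\Delta\lambda|\lesssim L^{-\theta-2}$ and $\theta+2<k$. Integrating in $r=|y|$ gives $|\lambda'|\lesssim rL^{-\theta-2}$, and hence $|\nabla^2\lambda|\lesssim L^{-\theta-2}$. So $\lambda$ is admissible.

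Finally, let $g^i\to g$ in $\mathcal G$. The functions $\lambda[g^i]$ are precompact in $C^1_{\rm loc}$, and every limit equals $\lambda[g]$ by the uniqueness just stated. ∎

### The unstable mode

For $\lambda=\lambda[g]$ define
$$F=\langle\Delta_yU,Y\rangle+\Lambda\mu^m\Psi(\xi)\langle pU^{p-1},Y\rangle .$$
Second derivatives of $\lambda$ drop out because $Y\perp Z_j$ for $j\ge0$. By scaling,
$$F=\mu^{-1}\sum_{i,l}C_{il}\lambda_i'\lambda_l'+C'\mu^{2m-1}\Psi(\xi)$$
with constants $C_{il},C'$. Since $\Psi(\xi^*)=0$, it follows that $|F|+L|F'|\lesssim\ell^{2m}$.

Let $a=a[g]$ be the radial solution of
$$\Delta a+\Omega^2a=g_{-1}-F,\qquad a(0)=-F(0)/\Omega(0)^2,\qquad a'(0)=0. \tag{5.3}$$
This equation oscillates rapidly. The next lemma is where the full dimension restriction is needed.

**Lemma 5.2.** *We have $|a|+\ell|a'|\lesssim\ell^{m+3/2+\sigma}$. The map $g\mapsto a[g]$ is continuous from $\mathcal G$ to $C^1_{\rm loc}$.*

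*Proof.* Let $\varrho(r)=(r+\varepsilon)^{(k-1)/2}\ell^{-1/2}$. We claim that every solution of $v''+\frac{k-1}rv'+\Omega^2v=0$ satisfies
$$\big[\varrho\,(|v|+\ell|v'|)\big](r)\lesssim\big[\varrho\,(|v|+\ell|v'|)\big](t)\qquad(0<t\le r). \tag{5.4}$$
On $(0,\varepsilon]$ this follows from $(v'^2+\Omega^2v^2)'\le CT^{-1}(v'^2+\Omega^2v^2)$.

On $[\varepsilon,\infty)$, use the Liouville–Green substitution $v=\mathcal A\,\tilde v(s)$, with $\mathcal A=r^{-(k-1)/2}\mu^{1/2}$ and $ds=\Omega\,dr$. It gives
$$\tilde v_{ss}+(1+Q)\tilde v=0,\qquad Q=\frac{\Delta\mathcal A}{\Omega^2\mathcal A}=O(\ell^2/r^2).$$
Since $\int|Q|\,ds\lesssim\int_\varepsilon^\infty\varepsilon r^{-2}dr=1$, the quantity $|\tilde v|+|\tilde v_s|$ varies by at most a bounded factor. Also $|v|+\ell|v'|\approx\mathcal A(|\tilde v|+|\tilde v_s|)$. This proves (5.4).

The pair $(a+F/\Omega^2,\ a')$ vanishes at $r=0$. It solves the first-order system for $(v,v')$ with forcing $((F/\Omega^2)',\ g_{-1})$, and
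$$|(F/\Omega^2)'|+\ell|g_{-1}|\lesssim\ell^{2m+1+\sigma}=\ell^{m+3/2+\sigma}L^{-1}.$$
By Duhamel's formula and (5.4),
$$|a+F/\Omega^2|+\ell|a'|\lesssim\frac1{\varrho(r)}\int_0^r(t+\varepsilon)^{\frac{k-1}2}L(t)^{-\theta(m+1+\sigma)-1}dt\lesssim\ell(r)^{m+3/2+\sigma}.$$
For $r\le T$ the last step holds because $L\approx T$. For $r\ge T$ it follows from the third inequality in (3.1). Since $F/\Omega^2=O(\ell^{2m+2})$, the bound on $a$ follows.

Continuity follows from local compactness and uniqueness for (5.3). ∎

## 6. Proof of Theorem 1

Fix $g\in\mathcal G$, and take $\lambda=\lambda[g]$ and $a=a[g]$. Set
$$\psi=S(a\eta Y),\qquad E=\Delta V+f(V),\qquad\mathcal N(v)=f(V+v)-f(V)-Pv .$$
For $u=V+\psi+\phi$ we have
$$\Delta u+f(u)=(\Delta+P)\phi+E+(\Delta+P)\psi+\mathcal N(\psi+\phi).$$
Steps 1–3 estimate the last three terms.

### Step 1: the error of $V$

We claim that
$$\|E\|_*\lesssim\varepsilon^{1/2},\qquad\langle E,\eta Y\rangle=F+O(\ell^{2m+\frac12}),\qquad\langle E,\eta Z_j\rangle=g_j+O(\ell^{2m+\frac12})\quad(j\ge0). \tag{6.1}$$

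By (3.2) and (3.3), $\Delta_zV+f(V)$ is $O(\ell^{m+2}d^{-4})$ for $z\in\Gamma B$, and $O(\ell^{m+2}d^{-2m-4})$ elsewhere. In both cases it is $O(\ell^{1/2}Wd^{-2})$. Moreover,
$$\frac{|\Delta_yV|}{W(d^{-2}+L^{-2})}\lesssim\ell^{-3/2}\,\frac{d^{5/2-m}}{L^2+d^2}.$$
If $m=2$, the right side is at most $\ell^{-3/2}L^{-3/2}=\ell^{3/4}$. If $m\ge5/2$, it is at most $\ell^{1-m}L^{-2}=\ell^m$. This proves the norm bound.

On $\mathbb R^k\times B$, Taylor's formula gives
$$H=\Lambda\mu^m\big[\Psi(\xi)+\tfrac12\nabla\Psi(\xi)\cdot(z-\xi)+O(d^2)\big].$$
The factor $\frac12$ arises because $|z-\gamma\xi|$ is symmetric in $(z,\xi)$. On the same set, $\Delta H$ and $U^{p-2}H^2$ are $O(\ell^{m+2})$. Therefore
$$E=\Delta_yU+\Lambda\mu^m\,pU^{p-1}\big[\Psi(\xi)+\tfrac12\nabla\Psi(\xi)\cdot(z-\xi)\big]+O(\ell^{m+2}d^{-2}).$$
Pair this with $\eta Z_j=O(\ell^{m-1}d^{-2m})$. The remainder contributes $O(\ell^{2m+1}|\log\ell|)$. Replacing $\eta$ by $1$ in the explicit terms costs $O(\ell^{2m+1})$. For $j=-1$ the explicit terms give $F$, by parity.

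Now let $j\ge0$. The Gram matrix $\langle\partial_{\lambda_i}U,\partial_{\lambda_j}U\rangle$ is constant in $\lambda$, so its Christoffel symbols $\langle\partial_{\lambda_i}\partial_{\lambda_l}U,Z_j\rangle$ vanish. Hence $\langle\Delta_yU,Z_j\rangle=A_j\Delta\lambda_j$. Using $pU^{p-1}Z_j=\partial_{\lambda_j}U^p$ and $\int U^pdz=\mu^m\int(U^\circ)^p$, we obtain
$$\langle E,\eta Z_j\rangle=A_j\Delta\lambda_j+\kappa\,\partial_{\lambda_j}\big(\mu^{q}\Psi(\xi)\big)+O(\ell^{2m+1/2}).$$
Finally, $\Psi(\xi)=\nu\cdot(\xi-\xi^*)+O(\ell^2)$ and $\nabla\Psi(\xi)=\nu+O(\ell)$. So (5.1) gives (6.1).

### Step 2: the term $(\Delta+P)\psi$

On $\mathbb R^k\times B$,
$$(\Delta+P)\psi=(g_{-1}-F)\,\eta Y+2\eta\,\nabla a\cdot\nabla_yY+a(\eta\Delta_yY+\rho_{-1}).$$
By (3.3), (3.5) and Lemma 5.2, the three terms are bounded by $C\ell^{-m-1}e^{-cd/\ell}$ times $\ell^{2m}$, $\ell^{2m+\sigma}$ and $\ell^{2m+1}$ respectively.

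We have $\langle Y,Z_j\rangle=\delta_{j,-1}$. We also have $\langle\nabla_yY,Y\rangle=0$, because $Y$ is normalised. Inserting $\eta^2$ changes these products by $O(e^{-c/\ell})$. Hence
$$\begin{gathered}\|(\Delta+P)\psi\|_*\lesssim\varepsilon^m,\qquad\langle(\Delta+P)\psi,\eta Y\rangle=g_{-1}-F+O(\ell^{2m+1}),\\ \langle(\Delta+P)\psi,\eta Z_j\rangle=O(\ell^{2m+\sigma})\quad(j\ge0).\end{gathered} \tag{6.2}$$

### Step 3: the nonlinear term

By Lemma 5.2,
$$|\psi|+W\lesssim\ell^{1/2+\sigma}(\ell/d)^\tau,\qquad\text{and so}\qquad(|\psi|+W)^{p-1}\lesssim\ell^2d^{-2}. \tag{6.3}$$
The derivative $f'$ is Hölder continuous with exponent $p-1$. So for $\|\phi_1\|,\|\phi_2\|\le1$,
$$\|\mathcal N(\psi)\|_*\lesssim\varepsilon,\qquad\|\mathcal N(\psi+\phi_1)-\mathcal N(\psi+\phi_2)\|_*\lesssim\varepsilon^2\|\phi_1-\phi_2\|. \tag{6.4}$$
On $\mathbb R^k\times B$, (3.4) gives $|\mathcal N(v)|\lesssim U^{p-2}v^2$. Thus for $\|\phi\|\le1$,
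$$|\langle\mathcal N(\psi+\phi),\eta Z_j\rangle|\lesssim\int_B\ell d^{-4}\,\ell^{1+2\sigma}(\ell/d)^{2\tau}dz\lesssim\ell^{2m+2\sigma}. \tag{6.5}$$

### Step 4: the fixed point

Apply Proposition 4.2 with $h=-E-(\Delta+P)\psi-\mathcal N(\psi+\phi)$. By (6.1), (6.2), (6.4) and the contraction principle, there are a unique symmetric $\phi$ with $\|\phi\|\le1$ and unique multipliers $c_j=c_j[g]$ such that $u=V+\psi+\phi$ satisfies
$$\Delta u+f(u)=\sum_jc_j\,SK_j,\qquad\langle\phi,\eta Z_j\rangle=0. \tag{6.6}$$
By (4.3), (6.1), (6.2) and (6.5),
$$c_{-1}=g_{-1}+O(\ell^{2m+2\sigma}),\qquad c_j=g_j+O(\ell^{2m+\sigma})\quad(j\ge0).$$
So for large $T$, the map $g\mapsto g-c[g]$ sends $\mathcal G$ into itself.

This map is continuous. Indeed, let $g^i\to g$. Then $\lambda[g^i]\to\lambda[g]$ and $a[g^i]\to a[g]$ in $C^1_{\rm loc}$. The corresponding $\phi^i$ are bounded in $W^{2,s}_{\rm loc}$ for every $s<\infty$. Along a subsequence, $\phi^i$ converges in $C^1_{\rm loc}$ and $c[g^i]$ converges weak-$*$. The limits satisfy (6.6) and $\|\phi\|\le1$. By uniqueness, $c[g^i]\to c[g]$.

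The Schauder–Tychonoff theorem now gives $g\in\mathcal G$ with $c[g]=0$. The corresponding $u$ solves $-\Delta u=|u|^{p-1}u$ in $\mathbb R^n$. It is $C^2$ by elliptic regularity, and it is odd in $z_N$.

### Step 5: positivity

On $\{z_N>0\}$ each positive bubble exceeds its mirror image, so $V>0$ there. On $\mathbb R^k\times B$ we have $V\ge U/2$ and $|\psi|\lesssim\varepsilon U$. Hence $V+\psi>0$ on $\{z_N>0\}$. On the part of this set where $d\le 2M\ell$, we even have $V+\psi\gtrsim\ell^{-m}$, which exceeds $W$.

Let $D=\{z_N>0,\ u<0\}$. By the above, $\overline D\subset\mathcal O$ and $0<-u\le W$ in $D$. Also $u=0$ on $\partial D$. By (6.3), the potential $Q=|u|^{p-1}$ is at most $C\varepsilon^2d^{-2}\le\delta_0d^{-2}$ in $D$. By (4.1), Lemma 2.1(b) applies with $v=-u$ and $\Theta=\Theta_1$, and it shows that $D$ is empty. The strong maximum principle gives $u>0$ for $z_N>0$, so $u$ solves (P).

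Finally, (3.2) and (6.3) show that $u\to0$ uniformly as $|z|\to\infty$, and that
$$\max_zu(y,z)\approx\ell^{-m}=L^{(N-2)/(N-3)}.$$
For $N=6$ the hypothesis reads $k\ge6$, which gives $p=2$ and every $n\ge12$. ∎

## 7. Proof of Theorem 2

The notation of Sections 3–6 is no longer in force. Let $n=3$. By [13] we may assume $p>5$. Put $\alpha=\frac2{p-1}$ and $\mathcal E=|\nabla u|^2+u^{p+1}$. Constants depend only on $p$.

We use the standard iteration lemma [14, Lemma 6.1]: if $J\ge0$ is bounded on $[a,b]$ and $J(r)\le\frac12J(R)+A(R-r)^{-s}$ for all $a\le r<R\le b$, then $J(a)\le C_sA(b-a)^{-s}$.

**Lemma 7.1.** *Let $u>0$ solve $-\Delta u=u^p$ near $\overline{B_{5\rho}(x)}\subset\mathbb R^3$, and let $I=\inf_{B_\rho(x)}u$. Then*
$$I\le C\rho^{-\alpha},\qquad\int_{B_\rho(x)}\mathcal E\le C\rho I^2 .$$

*Proof.* By scaling, take $x=0$ and $\rho=1$. Lemma 2.1(a), with $\Theta=u$ and $Q=u^{p-1}$, gives $I\le C$. Comparing $u$ with the Green potential of $u^p$ in $B_5$ gives $\int_{B_4}u^p\le CI$.

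In $B_4$, write $u$ as the Green potential of $u^p$ plus a positive harmonic function. By Harnack's inequality,
$$u(X)\le CI+\int_{B_4}\frac{u(X')^p}{|X-X'|}\,dX'\qquad(X\in B_3).$$
Let $S_t=\partial B_t$. For $2<t<3$, the $L^{p+1}(S_t)$ norm of $|\cdot-X'|^{-1}$ is at most $C\big|t-|X'|\big|^{\frac2{p+1}-1}$, which is integrable in $t$. Minkowski's inequality therefore gives
$$\int_2^3\|u\|_{L^{p+1}(S_t)}\,dt+\|u\|_{L^2(B_3)}\le CI. \tag{7.1}$$

Let $J(t)=\int_{B_t}u^{p+1}$. Writing $\nabla_S$ for the tangential gradient, the Pohozaev identity reads
$$\Big(\frac12-\frac3{p+1}\Big)J(t)=\int_{S_t}\Big(\frac t2|\nabla_Su|^2-\frac t2u_r^2-\frac{t\,u^{p+1}}{p+1}-\frac12uu_r\Big)\le\int_{S_t}\Big(\frac t2|\nabla_Su|^2+\frac{u^2}{8t}\Big).$$
The coefficient on the left is positive because $p>5$. Put $s=\frac{p+1}p$ and $G=u+|\nabla u|+|D^2u|$. Integrating by parts on $S_t$ and using Hölder's inequality, we get
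$$J(t)\le C\|u\|_{L^{p+1}(S_t)}\|G\|_{L^s(S_t)}\qquad(2<t<3).$$

Let $2\le r<R\le3$ and $h=R-r$. The interior $W^{2,s}$ estimate and (7.1) give
$$\|G\|_{L^s(B_{r+h/2})}\le C\big(J(R)^{1/s}+h^{-2}I\big).$$
By Chebyshev's inequality, there is $t\in(r,r+h/2)$ for which both
$$\|u\|_{L^{p+1}(S_t)}\le Ch^{-1}I\qquad\text{and}\qquad\|G\|_{L^s(S_t)}\le Ch^{-1}\big(J(R)^{1/s}+h^{-2}I\big).$$
Using $J(r)\le J(t)$, Young's inequality and $I\le C$, we obtain
$$J(r)\le\tfrac12J(R)+Ch^{-2(p+1)}I^2 .$$
The iteration lemma gives $J(2)\le CI^2$. Caccioppoli's inequality and (7.1) then give $\int_{B_1}|\nabla u|^2\le CI^2$. ∎

*Proof of Theorem 2.* Suppose $u$ solves (P). By boundary regularity it is $C^2$ up to the boundary. Put
$$b(x')=\partial_3u(x',0),\qquad D(r)=\int_{|x'|<r}b^2\,dx' .$$

Let $x=(x',t)$ with $t>0$, and let $I=\inf_{B_{t/6}(x)}u$. On the annulus $t/6<|X-x|<t$, the maximum principle gives
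$$u(X)\ge\frac I5\Big(\frac t{|X-x|}-1\Big).$$
Hence $b(x')\ge I/(5t)>0$. Combining this with Lemma 7.1,
$$t^{-3}\int_{B_{t/6}(x',t)}\mathcal E\le C\min\{b(x')^2,\ t^{-2-2\alpha}\}. \tag{7.2}$$

Let $0<r<R$, $h=R-r$, and $\Sigma=\{|X'|<r+h/2,\ 0<X_3<h\}$. If $X\in\Sigma$ and $|x-X|<X_3/7$, then $|x'|<R$, $x_3\approx X_3$ and $X\in B_{x_3/6}(x)$. Integrate (7.2) over $|x'|<R$, $t>0$, and split the $t$-integral at $\delta h$. By Fubini's theorem, for any $\delta>0$,
$$\int_\Sigma\mathcal E\le C\delta h\,D(R)+CR^2(\delta h)^{-1-2\alpha}. \tag{7.3}$$

Choose a smooth $\zeta\ge0$ on $\overline{\mathbb R^3_+}$, supported in $\overline\Sigma$, with $\zeta(x',0)=1$ for $|x'|\le r$ and $|\nabla\zeta|\le C/h$. Multiplying the equation by $\zeta\,\partial_3u$ gives
$$\frac12\int_{\partial\mathbb R^3_+}\zeta b^2=\int_{\mathbb R^3_+}\Big[\Big(\frac{|\nabla u|^2}2-\frac{u^{p+1}}{p+1}\Big)\partial_3\zeta-\partial_3u\,\nabla u\cdot\nabla\zeta\Big].$$
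So $D(r)\le Ch^{-1}\int_\Sigma\mathcal E$. Fixing $\delta$ small in (7.3), we get
$$D(r)\le\tfrac12D(R)+CR^2(R-r)^{-2-2\alpha}.$$
The iteration lemma on $[R_0,2R_0]$ yields $D(R_0)\le CR_0^{-2\alpha}$ for every $R_0>0$. Letting $R_0\to\infty$ gives $b\equiv0$, which contradicts $b>0$. ∎

## References

1. A. Bahri, Y. Y. Li, O. Rey, *On a variational problem with lack of compactness: the topological effect of the critical points at infinity*, Calc. Var. PDE 3 (1995).
2. G. Bianchi, H. Egnell, *A note on the Sobolev inequality*, J. Funct. Anal. 100 (1991).
3. Z. Chen, C.-S. Lin, W. Zou, *Monotonicity and nonexistence results to cooperative systems in the half space*, J. Funct. Anal. 266 (2014).
4. Z. Cheng, L.-H. Huang, W. Zou, *Nonexistence of positive solutions stable outside a compact set for the Lane–Emden system in a half-space*, arXiv:2611.10421.
5. E. N. Dancer, *Some notes on the method of moving planes*, Bull. Austral. Math. Soc. 46 (1992).
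6. M. del Pino, F. Mahmoudi, M. Musso, *Bubbling on boundary submanifolds for the Lin–Ni–Takagi problem at higher critical exponents*, arXiv:1107.5566.
7. M. del Pino, M. Musso, F. Pacard, *Bubbling along boundary geodesics near the second critical exponent*, J. Eur. Math. Soc. 12 (2010).
8. S. Deng, F. Mahmoudi, M. Musso, *Concentration at submanifolds for an elliptic Dirichlet problem near high critical exponents*, arXiv:1606.03666.
9. L. Dupaigne, A. Farina, T. Petitt, *Liouville-type theorems for the Lane–Emden equation in the half-space and cones*, arXiv:2207.06049.
10. L. Dupaigne, B. Sirakov, Ph. Souplet, *A Liouville-type theorem for the Lane–Emden equation in a half-space*, Int. Math. Res. Not. (2022); arXiv:2003.11466.
11. M. J. Esteban, P.-L. Lions, *Existence and non-existence results for semilinear elliptic problems in unbounded domains*, Proc. Roy. Soc. Edinburgh A 93 (1982).
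12. A. Farina, *On the classification of solutions of the Lane–Emden equation on unbounded domains of $\mathbb R^N$*, J. Math. Pures Appl. 87 (2007).
13. B. Gidas, J. Spruck, *A priori bounds for positive solutions of nonlinear elliptic equations*, Comm. PDE 6 (1981).
14. E. Giusti, *Direct Methods in the Calculus of Variations*, World Scientific, 2003.
15. Y. Li, Ph. Souplet, *Liouville theorem for monotone solutions of the Lane–Emden system in a half-space*, arXiv:2611.02113.
16. V. Moroz, J. Van Schaftingen, *Nonexistence and optimal decay of supersolutions to Choquard equations in exterior domains*, J. Differential Equations 254 (2013); arXiv:1203.3154.
17. P. Quittner, Ph. Souplet, *Superlinear Parabolic Problems*, 2nd ed., Birkhäuser, 2019.
18. O. Rey, *The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent*, J. Funct. Anal. 89 (1990).
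19. J. Serrin, H. Zou, *Non-existence of positive solutions of Lane–Emden systems*, Differential Integral Equations 9 (1996).
20. Ph. Souplet, *The proof of the Lane–Emden conjecture in four space dimensions*, Adv. Math. 221 (2009).
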